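\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\gen}[1]{\langle #1\rangle}
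\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Arithmeticity of the action of $\Aut(F_3)$\\ on the homology of finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite quotient $G$ of the free group $F_3$ determines a cover of a wedge of three circles, and a finite index subgroup of $\Aut(F_3)$ acts on the homology of that cover. We prove that this action is arithmetic on every isotypic component, with no hypothesis on the cover. We then show that the action on the whole homology is arithmetic if and only if $G$ does not map onto the group $C_4\rtimes Q_8$ of order $32$. In the remaining cases the image is thin.
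\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{relation module} of an epimorphism $\pi:F_n\to G$ from a free group onto a finite group is $H_1(R;\Z)$, where $R=\ker\pi$. It is the first homology of a regular $G$-cover of a wedge of $n$ circles. The finite index subgroup
\[
\Gamma:=\{\alpha\in\Aut(F_n):\pi\alpha=\pi\}
\]
acts on it and commutes with $G$. These representations play a role in several places:
\begin{enumerate}
\item Grunewald--Lubotzky \cite{GL} used them to construct many virtual arithmetic quotients of $\Aut(F_n)$, and to prove that $\Aut(F_3)$ is large.
\item They are an ingredient in the construction of arithmetic quotients of mapping class groups by Grunewald--Larsen--Lubotzky--Malestein \cite{GLLM}.
\item They are the analogues for graphs of the higher Prym representations. Farb--Hensel \cite{FH1} proved that for $n\ge3$ they have no nonzero finite orbits.
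\end{enumerate}

The first question about such a representation is how large its image is. The main theorem of \cite{GL} says that the image contains an arithmetic subgroup of the semisimple part of the centralizer of $G$, provided that $n\ge4$ and that $R$ contains a \emph{primitive} element (a member of a basis). For $n=3$, as far as we know, only particular covers, such as the cyclic ones in \cite{GL}, have been treated. There are two difficulties. There may be no primitive element in $R$; indeed Malestein--Putman \cite{MP} found representations of $G$ in which no primitive element has a nonzero fixed vector. Moreover, for $n=3$ the centralizer of $G$ has factors of real rank one, where no general arithmeticity criterion applies. Here we settle the case $n=3$ for every $G$ and every $\pi$.

From now on $F=F_3$. We work with the dual of the rational relation module,
\[
W:=H^1(R;\Q)=H^1(F;\Q[G])=\bigoplus_A W_A,\qquad W_A:=H^1(F;A),
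\]
where $A$ runs over the simple factors of $\Q[G]$. Each $W_A$ is a free right $A$-module, of rank $3$ for the trivial factor and of rank $2$ otherwise. Let $\SL(W_A)$ be the $\Q$-group of its automorphisms of reduced norm one, and put $\SL(W):=\prod_A\SL(W_A)$. We write $\rho$ for the action of $\Gamma$ on $W$ and $\Delta:=\rho(\Gamma)$ for its image. A group of automorphisms of $W$ is \emph{arithmetic} if it is commensurable with the stabilizer in $\SL(W)$ of a lattice, and likewise for $W_A$.

\begin{theorem}[{\bf Arithmeticity on each component}]\label{thm:components}
Let $\pi:F_3\to G$ be any epimorphism onto a finite group, and let $A$ be a simple factor of $\Q[G]$. Then the image of $\Delta$ in $\GL(W_A)$ is arithmetic. The subgroup $\Delta\cap\SL(W_A)$ is Zariski dense in $\SL(W_A)$, and it is arithmetic if $\SL(W_A)$ has real rank at least two.
\end{theorem}

In particular, the identity component of the Zariski closure of $\Delta$ is $\SL(W)$. One might expect $\Delta$ itself to be arithmetic, as in \cite{GL}. There is exactly one obstruction to this, namely the group of order $32$
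\[
\Df:=\gen{x,s,t\mid s^4=t^4=[s,t]=1,\ x^2=t^2,\ xsx^{-1}=s^{-1},\ xtx^{-1}=t^{-1}}\cong C_4\rtimes Q_8 .
\]

\begin{theorem}[{\bf Arithmetic or thin}]\label{thm:main}
The group $\Delta$ is arithmetic if and only if $G$ has no quotient isomorphic to $\Df$.
\end{theorem}

So for every sufficiently deep cover, $\Delta$ has infinite index in the integer points of its Zariski closure, although all its projections to the simple factors are lattices.

\para{Method of proof of Theorems \ref{thm:components} and \ref{thm:main}}
As in \cite{GL,GLLM}, the plan is to find a lattice in a horospherical subgroup and then apply an arithmeticity criterion. The evident unipotent elements, the edge slides of \cite{FH1}, involve only two of the three generators and do not suffice. If some primitive element has a nonzero fixed vector in $A$, we obtain the missing ones in \S\ref{sec:first} by an induction on word length. If there is no such element, we apply the criterion in \S\ref{sec:second} to a smaller group first, and use its diagonal matrices to enlarge the unipotent subgroup.

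The rank one factors are commensurable with hyperbolic reflection groups, and are treated in \S\ref{sec:rankone}. The one attached to $Q_8$ virtually retracts onto the affine Weyl group of type $D_4$. In \S\ref{sec:thin} we show that the four affine actions that come from the four $Q_8$-quotients of $\Df$ satisfy a linear relation. In \S\ref{sec:independence} we prove that nothing else ties the rank one factors together.

\section{Some algebra of cocycles}\label{sec:algebra}

This section fixes notation and states the two outside results that are used repeatedly.

\subsection{Slides}
We let $F$ act on $\Q[G]$-modules through $\pi$, which we often omit from the notation. A cocycle satisfies $\varphi(gh)=\varphi(g)+g\varphi(h)$, and its values on a basis can be prescribed freely. We put $\alpha^*\varphi=\varphi\circ\alpha$ and $\rho(\alpha)=(\alpha^{-1})^*$. A cocycle restricts to a homomorphism on $R$, with $\varphi(gwg^{-1})=g\varphi(w)$ for $w\in R$. A cocycle on a subgroup $E\subset F$ is a coboundary if and only if it vanishes on $R\cap E$, since finite groups have no rational cohomology.

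A Nielsen move changes the values of a cocycle on a basis by an elementary matrix, or by a monomial matrix with entries in $\pm G$. Also $\Gamma$ fixes all coboundaries. So the reduced norms of elements of $\Delta$ are roots of unity, and $\Delta\cap\SL(W)$ has finite index in $\Delta$.

When we describe an automorphism, basis elements that are not mentioned are fixed. For a basis $(x,y,z)$ and $w,w'\in R\cap\gen{y,z}$, the \emph{slide} $x\mapsto wxw'$ lies in $\Gamma$ and acts by
\begin{equation}\label{eq:slide}
\varphi(x)\longmapsto\varphi(x)+\varphi(w)+x\varphi(w').
\end{equation}
Here $\varphi(w)=\partial_y(w)\varphi(y)+\partial_z(w)\varphi(z)$, where $\partial_y,\partial_z$ are the Fox derivatives.

\begin{lemma}\label{lem:fox}
Let $B$ be the subalgebra generated by $y,z$ in a quotient algebra of $\Q[G]$. The pairs $(\partial_y w,\partial_z w)$ with $w\in R\cap\gen{y,z}$ span $\{(p,q)\in B^2:p(y-1)+q(z-1)=0\}$ over $\Q$.
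\end{lemma}
\begin{proof}
For $B=\Q[\pi\gen{y,z}]$ this says that the closed loops span the cycle space of the Cayley graph. In general $B$ is a direct factor of that algebra.
\end{proof}

We use the following theorem of Dunwoody \cite{Du} to choose bases: if a finite solvable group can be generated by two elements, then $\Aut(F)$ acts transitively on its generating triples.

\subsection{Unipotent elements}
For a group $\Lambda$ of automorphisms of a $\Q$-vector space, put
\[
\Nc(\Lambda):=\{X: X^2=0\text{ and }1+kX\in\Lambda\text{ for some integer }k\ne0\}.
\]
This set is stable under rational multiples and under conjugation by $\Lambda$. If $X,Y\in\Nc(\Lambda)$ and $XY=YX=0$, then $X+Y\in\Nc(\Lambda)$. Moreover
\begin{equation}\label{eq:comm}
X,Y\in\Nc(\Lambda)\ \text{ and }\ YX=0\quad\Longrightarrow\quad XY\in\Nc(\Lambda),
\end{equation}
because the commutator of $1+kX$ and $1+kY$ is then $1+k^2XY$.

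The arithmeticity criterion we need is a special case of Theorem 2.16 of Benoist--Miquel \cite{BM}, which completes work of Raghunathan \cite{Ra}, Venkataramana \cite{Ve}, Oh \cite{Oh} and Benoist--Oh \cite{BO}.

\begin{theorem}[{\bf Horospherical criterion}]\label{thm:criterion}
Let $\mathbf G$ be an almost $\Q$-simple group of real rank at least two, and let $\mathbf U$ be the unipotent radical of a proper parabolic $\Q$-subgroup. A Zariski dense subgroup of $\mathbf G(\Z)$ that contains a finite index subgroup of $\mathbf U(\Z)$ has finite index in $\mathbf G(\Z)$.
\end{theorem}

We say that a simple factor $A$ of $\Q[G]$ is \emph{of the first kind} if $z-1$ is not invertible in $A$ for some primitive $z$, and \emph{of the second kind} otherwise. This distinction is due to Farb--Hensel \cite{FH2}.

\section{Factors of the first kind}\label{sec:first}

In this section we attach a horospherical lattice in $\Delta$ to each primitive element, and deduce Zariski density for the factors of the first kind.

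\subsection{The horospherical subgroup of a primitive element}
Fix a primitive $z$, let $m$ be the order of $\pi(z)$, and put $e=\frac1m(1+z+\dots+z^{m-1})$ and $f=1-e$. The map $\lambda_z:W\to e\Q[G]$, $\varphi\mapsto e\varphi(z)$, is a well-defined surjection of right modules. Let $U_z$ be the space of $\Q[G]$-endomorphisms of $W$ that vanish on $\ker\lambda_z$ and take values in $\ker\lambda_z$.

\begin{proposition}\label{prop:horo}
We have $U_z\subset\Nc(\Delta)$.
\end{proposition}

The proof depends on a lemma about invariant subspaces. Call $(x,y)$ a \emph{frame} if $(x,y,z)$ is a basis. Let $\Fc$ be the set of frames obtained from a given one by repeating the moves
\begin{equation}\label{eq:moves}
(x,y)\mapsto(y,x),\qquad (x,y)\mapsto(axa',y)\quad(a,a'\in\gen{y,z}).
\end{equation}
If $(x,y)\in\Fc$ and $g\in\gen{x,y}$, then $(g^{-1}xg,g^{-1}yg)\in\Fc$, by induction on the length of $g$.

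Let $M$ be a finite dimensional $\Q[G]$-module and $Z(M)$ the space of cocycles $F\to M$ that vanish at $z$. Write $[u,v]_{x,y}$, or just $[u,v]$, for the element of $Z(M)$ with values $u,v$ at $x,y$. Note that $[v,0]_{axa',y}=[a^{-1}v,0]_{x,y}$.

\begin{lemma}\label{lem:saturation}
Let $L\subset Z(M)$ be a subspace that is invariant under the stabilizer of $z$ in $\Gamma$, and put $S:=\{s\in M:[s,0]_{x,y}\in L\text{ for all }(x,y)\in\Fc\}$.
\begin{enumerate}
\item[(i)] If $(x,y)\in\Fc$, $\psi\in L$ and $\psi(y)\in(z-1)M$, then $\psi(y)\in S$.
\item[(ii)] $L$ contains $Z(\Q[G]S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $B=\Q[\pi\gen{y,z}]$, with its standard inner product. If $u\in eB$ and $e(y-1)u=0$, then $\gen{(y-1)u,u}=0$, and so $(y-1)u=0$ because $y$ is orthogonal. Hence the right ideals $fB$ and $(y-1)eB$ meet trivially. As $B$ is semisimple, there is $p\in B$ with $pf=f$ and $p(y-1)e=0$. By Lemma \ref{lem:fox}, every $bp$ with $b\in B$ is a linear combination of elements $\partial_yw$ with $w\in R\cap\gen{y,z}$. Put $v=\psi(y)$, so that $pv=v$. Then \eqref{eq:slide} gives $[bv,0]\in L$ for all $b\in B$.

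Thus $[v,0]_{axa',y}\in L$ for all $a,a'$. The same argument, with the members of the frame exchanged, gives $[0,v]_{axa',y}\in L$. So the property that $[v,0]$ and $[0,v]$ lie in $L$ holds for $(x,y)$ and passes along the moves \eqref{eq:moves}. This proves (i).

(ii) We first show that for every $(x,y)\in\Fc$,
\begin{equation}\label{eq:square}
[\Sigma,\Sigma]\subset L,\qquad\text{where }\Sigma:=\Q[\gen{x,y}]S .
\end{equation}
Put $\delta v=[(x-1)v,(y-1)v]$ and $L_0=L\cap[\Sigma,\Sigma]$. We use the identity
\[
g\,\psi(g^{-1}hg)=\psi(h)+(h-1)\psi(g).
\]
For $s\in S$ and $g\in\gen{x,y}$, the cocycle $\psi=[s,0]_{g^{-1}xg,\,g^{-1}yg}$ lies in $L_0$, and the identity gives $\psi+\delta\psi(g)=[gs,0]_{x,y}$. By symmetry, $L_0+\delta\Sigma=[\Sigma,\Sigma]$.

Next let $w\in R\cap\gen{x,y}$. Conjugating $x$ and $y$ by $w$, while fixing $z$, sends $\psi$ to $\psi+\delta\psi(w)$. So $\delta\psi(w)\in L$ for $\psi\in L_0$. Since $\delta\Sigma$ vanishes at $w$, we get $\delta\Sigma'\subset L$, where $\Sigma'$ is the span of all $\psi(w)$ with $\psi\in[\Sigma,\Sigma]$ and $w\in R\cap\gen{x,y}$. Now $\Sigma'$ is an $\gen{x,y}$-submodule, and every cocycle $\gen{x,y}\to\Sigma/\Sigma'$ is a coboundary. These cocycles form a space of dimension $2\dim\Sigma/\Sigma'$, so $\Sigma'=\Sigma$. This proves \eqref{eq:square}.

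It remains to show that $\Sigma$ is stable under $z$, for then $\Sigma=\Q[G]S$. Let $\Sigma_k$ be the span of the $g(x,y)s$ with $s\in S$ and $g$ a positive word of length at most $k$, and let $\Sigma_{-1}=0$. We prove by induction that $(z-1)\Sigma_k\subset S$. For $k=0$ this holds because $[zs,0]_{x,y}=[s,0]_{z^{-1}x,y}$.

Let $g$ have length $k\geq1$. By symmetry we may assume that it begins with $x$. If $h$ is a positive word of length $j\le k-1$, then applying its letters one at a time and using the induction hypothesis gives $h(zx,y)s\in h(x,y)s+\Sigma_{j-1}$. Hence
\[
g(zx,y)s\in z\,g(x,y)s+\Sigma_{k-1}.
\]
Since $[0,v]_{zx,y}=[0,v]_{x,y}$, the inclusion \eqref{eq:square} for the two frames $(zx,y)$ and $(x,y)$ shows that $[0,(z-1)g(x,y)s]\in L$. By (i), $(z-1)g(x,y)s\in S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:horo}]
Take $M=\Q[G]e$. Every element of $U_z$ has the form $\varphi\mapsto\psi\cdot\lambda_z(\varphi)$ with $\psi\in Z(M)$. Let $L$ be the set of $\psi$ for which this map lies in $\Nc(\Delta)$. It is a subspace, and it is invariant under the stabilizer of $z$, which preserves $\lambda_z$. For every frame, the slide $x\mapsto z^mx$ shows that $[e,0]\in L$. So $e\in S$, and $L=Z(M)$ by Lemma \ref{lem:saturation}.
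\end{proof}

\subsection{Zariski density}
Boggi--Putman--Salter \cite[Theorem D$'$]{BPS} proved that the rational homology of a finite branched cover of a closed surface is spanned by lifts of simple closed curves together with cycles lying over the pieces of any given pants decomposition. We apply this to a sphere with four marked points, whose complement has fundamental group $F$. Each simple closed curve, including those around the marked points, and each of the two pairs of pants is carried by a rank two free factor. It follows that \emph{a nonzero class in $W$ is nonzero on some rank two free factor}.

\begin{proposition}\label{prop:irreducible}
The only $\Gamma$-invariant $A$-submodules of $W_A$ are $0$ and $W_A$.
\end{proposition}
\begin{proof}
For the trivial factor, $\Gamma$ acts through a finite index subgroup of $\GL_3(\Z)$. So let $A$ be nontrivial, and let $L\ne0$ be an invariant submodule. For a primitive $z$ we can apply Lemma \ref{lem:saturation} to the preimage of $L$ in $Z(A)$. The resulting space $S=S_z$ is a right ideal of $A$. As $A$ is simple, $S_z\neq0$ implies $L\supset W_A\cap\ker\lambda_z$.

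Choose $\varphi\in L$ and a basis $(x,y,z)$ with $\varphi$ nonzero on $\gen{y,z}$. The span $P$ of $\varphi(R\cap\gen{y,z})$ is a nonzero $\gen{y,z}$-module. By \eqref{eq:slide}, $L$ contains the cocycles with values $(v,0,0)$, $v\in P$. If $z$ or $y$ acts nontrivially on $P$, then $S_z\ne0$ or $S_y\ne0$ by Lemma \ref{lem:saturation}(i). Otherwise the restriction of $\varphi$ is cohomologous to a nonzero homomorphism $\gen{y,z}\to P$. Then, say, $\lambda_z(\varphi)\ne0$, and the slides $x\mapsto z^mx$ give $\lambda_z(\varphi)\in S_z$. In all cases we may assume that $L\supset W_A\cap\ker\lambda_z$.

Keeping $z$, choose the basis so that $x\ne1$ in $A$, and take $0\ne v\in(x-1)A$. The cocycle with values $(0,v,0)$ lies in $L$, so $S_x\neq0$ by Lemma \ref{lem:saturation}(i). Thus $L$ contains all cocycles that vanish at $z$ or at $x$, and these span $W_A$.
\end{proof}

\begin{corollary}\label{cor:first}
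If $A$ is of the first kind, then $\Delta\cap\SL(W_A)$ is Zariski dense in $\SL(W_A)$. It is arithmetic if the real rank is at least two.
\end{corollary}
\begin{proof}
Choose $z$ with $e\ne0$ in $A$, so that $K:=W_A\cap\ker\lambda_z$ is neither $0$ nor $W_A$. By Proposition \ref{prop:horo}, $\Delta\cap\SL(W_A)$ contains a lattice in the horospherical group $1+\Hom_A(W_A/K',K')$ for each $\Gamma$-translate $K'$ of $K$. By Proposition \ref{prop:irreducible}, these translates span $W_A$ and have intersection zero.

Extend scalars from the center of $A$ to $\C$, so that the $K'$ become subspaces of equal dimension in a complex vector space. A subspace that is invariant under the horospherical group of $K'$ either contains $K'$ or is contained in it. Comparing dimensions, we see that these groups together act irreducibly. By McLaughlin \cite{Mc}, an irreducible complex linear group generated by one-parameter groups of transvections is special linear or symplectic. In dimension greater than two ours is not symplectic, as it contains two such groups with the same center or the same axis. This gives Zariski density, and Theorem \ref{thm:criterion} gives the rest.
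\end{proof}

\section{Factors of the second kind}\label{sec:second}

For these factors Proposition \ref{prop:horo} gives no information, so the horospherical lattice has to be found in another way.

\begin{proposition}\label{prop:second}
If $A$ is of the second kind, then $\SL(W_A)$ has real rank at least two and $\Delta\cap\SL(W_A)$ is arithmetic.
\end{proposition}

Let $\Ab$ be the product of all factors of the second kind, and let $\bar\Delta$ be the image of $\Delta$ in $\GL(H^1(F;\Ab))$. Given a basis $(x,y,z)$, each class contains a unique cocycle with $\varphi(z)=0$. The column $(\varphi(x),\varphi(y))$ then identifies $\bar\Delta$ with a subgroup of $\GL_2(\Ab)$. Writing $E_{ij}$ for the matrix units, define subspaces
\[
M_1:=\{b\in\Ab:bE_{12}\in\Nc(\bar\Delta)\},\qquad M_2:=\{b\in\Ab:bE_{21}\in\Nc(\bar\Delta)\}.
\]
Let $B_1$ and $B_2$ be the subalgebras of $\Ab$ generated by $y,z$ and by $x,z$. Since $z-1$ is invertible, Lemma \ref{lem:fox} gives $B_i\subset M_i$.

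Every simple component of $B_i$ is noncommutative. Indeed, a homomorphism from a free group of rank two to a finite cyclic group kills a primitive element. We call a component \emph{large} if it is not a totally definite quaternion algebra.

\begin{lemma}\label{lem:levi}
If $C$ is a large component of $B_1$ or $B_2$, then $M_1$ and $M_2$ are stable under left and right multiplication by $C$.
\end{lemma}
\begin{proof}
Say $C\subset B_1$, with identity $\varepsilon$. Embed $\SL_2(C)$ in $\GL_2(\Ab)$ by $g\mapsto g+1-\varepsilon$. The group $\bar\Delta\cap\SL_2(C)$ contains a lattice of upper unipotent matrices. It is normalized by some $1+kE_{21}$, which acts on $\SL_2(C)$ as $1+k\varepsilon E_{21}$ does. Its Zariski closure is therefore normalized by the Weyl element, and so equals $\SL_2(C)$. This group has real rank at least two, so $\bar\Delta\cap\SL_2(C)$ is arithmetic by Theorem \ref{thm:criterion}.

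In particular $\bar\Delta$ contains $\diag(c,\varepsilon)$ and $\diag(\varepsilon,c)$ for all $c$ in an arithmetic subgroup of $\SL_1(C)$. Conjugation shows that $M_1$ and $M_2$ are stable under multiplication by $c-\varepsilon$ on either side. As $C$ is large, $\SL_1(C\otimes\R)$ is noncompact, so the elements $c$ span $C$ by the Borel density theorem. The elements $c-\varepsilon$ then span a nonzero ideal of $C$, that is, all of $C$.
\end{proof}

\begin{lemma}\label{lem:large}
For each factor $A$ of $\Ab$ there is a basis for which both $B_1$ and $B_2$ have a large component with nonzero image in $A$.
\end{lemma}
\begin{proof}
In a totally definite quaternion algebra, $g+g^{-1}$ is central for every $g$ of finite order. So it suffices to find a basis such that, in $A$, the element $z+z^{-1}$ commutes with neither $x$ nor $y$. If $z+z^{-1}$ is not central, we achieve this by replacing $x$ or $y$ by $xy$ if necessary.

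Suppose then that $t+t^{-1}$ is central in $A$ for every primitive $t$, and consider an irreducible complex representation of $A$. Since $x^{\pm1}y^{\pm1}$ and the like are primitive, the squares and anticommutators of $x-x^{-1}$, $y-y^{-1}$, $z-z^{-1}$ are scalars. These three elements thus generate an algebra of dimension at most $8$. No two members of a basis commute in $A$, so the representation has degree $2$ and no primitive element is scalar. Hence $x,y,z$ have determinant one, and the image of $G$ is a finite subgroup of $\SL_2(\C)$.

Such a group is generated by two elements, and is either solvable or $\SL_2(\Fb_5)$. In the first case, Dunwoody's theorem gives a basis in which $x,y$ generate it. In the second case, so does Gilman's theorem \cite{Gi} that $\Aut(F)$ is transitive on the normal subgroups with quotient $\PSL_2(\Fb_5)$, since the center of $\SL_2(\Fb_5)$ is its Frattini subgroup. Multiplying $z$ by a word in $x,y$ now yields a primitive element equal to $1$ in $A$, a contradiction.
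\end{proof}

\begin{lemma}\label{lem:full}
For a basis as in Lemma \ref{lem:large} we have $A\subset M_1\cap M_2$.
\end{lemma}
\begin{proof}
Let $C_1,C_2$ be the two large components, with identities $\varepsilon_1,\varepsilon_2$.

Suppose first that both $\varepsilon_i$ map to $1\in A$. The algebra $D$ generated by $C_1$ and $C_2$ then maps onto $A$. It is stable under the positive involution $g\mapsto g^{-1}$, hence semisimple. Let $c$ be the identity of the component of $D$ that maps isomorphically to $A$. Then $c\varepsilon_i=c$, so $cy=c\varepsilon_1y=\varepsilon_1yc=yc$ lies in $cD$, and likewise for $x$ and $z$. Thus $c$ is central in $\Ab$ and $c\Ab=cD$. So $A=cD\subset D$. As $1\in M_i$, Lemma \ref{lem:levi} gives $A\subset M_i$.

Otherwise one of the $\varepsilon_i$, which we call $e$, maps to an idempotent of $A$ other than $0$ and $1$. Put $f=1-e$. By Lemma \ref{lem:levi}, $M_i$ contains $e$ and $f$, and with each element $m$ it contains $eme$, $emf$, $fme$ and $fmf$. If $p\in e\Ab f$ and $pE_{ij}\in\Nc(\bar\Delta)$ for one pair $(i,j)$, then this holds for all four pairs. To see this, use \eqref{eq:comm} to multiply on the left by $eE_{12}$ or $eE_{21}$, and on the right by $fE_{12}$ or $fE_{21}$. So $P:=eM_if$ does not depend on $i$, and neither does $Q:=fM_ie$. Further applications of \eqref{eq:comm} give
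\[
(eM_ie)P\subset P,\qquad P(fM_if)\subset P,\qquad PQ+QP\subset M_1\cap M_2 ;
\]
for the last one, write for instance $pqE_{12}=(pE_{11})(qE_{12})$.

Let $D_f$ be the algebra generated by $fM_1f$ and $fM_2f$. These inclusions show that $P+D_f$ is stable under left multiplication by $M_1$ and $M_2$, which generate $\Ab$. Hence $P+D_f=\Ab f$, and so $P=e\Ab f$. Similarly $Q=f\Ab e$. Therefore $M_i\supset P+Q+PQ+QP\supset A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Since $A$ contains a copy of $C_1$, the group $\SL(W_A)$ has real rank at least two. By Lemma \ref{lem:full}, $\bar\Delta$ contains lattices in two opposite horospherical subgroups of $\SL(W_A)$. So $\bar\Delta\cap\SL(W_A)$ is arithmetic by Theorem \ref{thm:criterion}.

We still have to separate $A$ from the factors of the first kind. Those of higher rank may be divided out, by Corollary \ref{cor:first}. By Lemma \ref{lem:fox} there is a slide whose Fox derivatives lie in the component $C_1$ of $\Q[\pi\gen{y,z}]$ and which is nontrivial on $W_A$. It is trivial on every factor of rank one, since $C_1$ does not embed in such a factor. Its commutator with a suitable element of $\Delta$ lying over $\bar\Delta\cap\SL(W_A)$ is noncentral on $W_A$ and trivial on all other remaining factors. The elements that are trivial on those factors thus form a noncentral subgroup of $\SL(W_A)$ that is normalized by an arithmetic group. By the Margulis normal subgroup theorem \cite{Ma}, this subgroup is arithmetic.
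\end{proof}

\section{Factors of rank one}\label{sec:rankone}

We now finish the proof of Theorem \ref{thm:components}, and establish the properties of the rank one lattices that are needed for Theorem \ref{thm:main}.

\subsection{The seven types}
The group $\SL(W_A)$ has real rank one exactly when $A$ is a nontrivial factor and $A\otimes\R$ is $\R$, $\C$ or $\Hb$. We denote such a factor by the homomorphism $\sigma:F\to A^\times$. Let $G_\sigma$ be its image and $R_\sigma$ its kernel. The group $\Gamma_\sigma:=\{\alpha:\sigma\alpha=\sigma\}$ acts on $W_\sigma:=W_A$ by a representation $\rho_\sigma$.

Let $\omega\in\C$ be a primitive cube root of unity, $\Hc$ the Hurwitz order, and $\pf=(1+i)\Hc$. Thus $\pf$ consists of the quaternions with integer coordinates of even sum. The possible groups $G_\sigma$ are classical \cite{Vi}. They are listed below, with generators $\xi,\eta$, an order $\Oc\subset A$ and an ideal $\qf$. Here $Q_{12}$ is the dicyclic group of order $12$.
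\[
\begin{array}{c|c|c|c}
G_\sigma&(\xi,\eta)&\Oc&\qf\\\hline
C_2,\ C_3,\ C_4,\ C_6&(\text{a generator},\,1)&\Z[\xi]&\Oc\\
Q_8&(i,j)&\Hc&\pf\\
\SL_2(\Fb_3)&\big(\tfrac{1+i+j+k}2,\tfrac{1+i+j-k}2\big)&\Hc&\pf\\
Q_{12}&(-\omega,j)&\Z[\omega]+\Z[\omega]j&\Oc
\end{array}
\]
Each of these groups has only one faithful factor of this sort, so distinct rank one factors have distinct kernels. By Dunwoody's theorem there is a basis with $\sigma(x,y,z)=(\xi,\eta,1)$, which we call \emph{standard}. We normalize cocycles by $\varphi(x)=0$ and use the column $(\varphi(y),\varphi(z))$ as coordinates. Put
\[
u^+(b)=\mat1b01,\qquad u^-(b)=\mat10b1,\qquad\Lambda:=\gen{u^+(\Oc),u^-(\qf)}.
\]

\begin{lemma}\label{lem:lattice}
The group $\Lambda$ is contained in $\rho_\sigma(\Gamma_\sigma)$ and has finite index in $\GL_2(\Oc)$.
\end{lemma}
\begin{proof}
Multiplying $y$ on either side by the elements $x^kzx^{-k}$ gives $u^+(\Z[\xi]+\eta\Z[\xi])$. This is $u^+(\Oc)$ except for $Q_8$. In that case $x\mapsto zx$ acts as $u^+(\zeta)$, where $\zeta=-(j-1)(i-1)^{-1}=\frac12(-1-i+j-k)$, and again we get $u^+(\Oc)$.

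For $w\in R_\sigma\cap\gen{x,y}$, the slide $z\mapsto wz$ acts as $u^-(\partial_yw)$. These derivatives form a left $\Z[G_\sigma]$-module, and the following ones generate $\qf$. In the cyclic cases, $\partial_yy=1$. For $Q_8$, $\partial_y(y^2x^{-2})=1+j$ and $\partial_y(xyx^{-1}y)=i-j$. For $\SL_2(\Fb_3)$, $\partial_y(xyxy^{-2})=k-1$. For $Q_{12}$, $\partial_y(yxy^{-1}x)=1-\xi^{-1}$, which is a unit.

The squared covering radii of $\Z$, $\Z[\omega]$, $\Z[i]$, $\Z[\omega]+\Z[\omega]j$, $\Hc$, $\pf$ are $\frac14,\frac13,\frac12,\frac23,\frac12,1$. So the product of the covering radii of $\Oc$ and $\qf$ is less than $1$. Hence a column in $\Oc^2$ with two nonzero entries can be shortened by $u^+(\Oc)$ or by $u^-(\qf)$. Every coset $\Lambda g$ in $\GL_2(\Oc)$ thus contains a matrix with a zero in its first column. Such matrices lie in finitely many cosets of $u^+(\Oc)$ and $u^-(\qf)$, because $\Oc^\times$ is finite.
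\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:components}]
Combine Corollary \ref{cor:first}, Proposition \ref{prop:second} and Lemma \ref{lem:lattice}, noting that $\Gamma$ has finite index in $\Gamma_\sigma$.
\end{proof}

\subsection{A reflection group and its retraction}\label{subsec:retraction}
The description of quaternionic modular groups by reflections is due to Johnson--Weiss \cite{JW}. We set up what we need directly. The group $\GL_2(\Hb)$ acts on $\Hb\cup\{\infty\}$, where a column $(a,b)$ represents $p=ab^{-1}$. Then $u^+(b)$ is translation by $b$. If $\iota(p)=\bar p^{-1}$ is the inversion in the unit sphere, then $u^-(b)=\iota\,u^+(\bar b)\,\iota$.

For the inner product $\mathrm{Re}(p\bar q)$, the lattice $\pf$ is a root lattice of type $D_4$, with weight lattice $\Hc$. Let $c_0,c_1,c_2,c_3$ be simple reflections of its Weyl group $\Cc_0$, with $c_0$ at the central node, and let $\theta$ be the highest root. Let $c_4$ be the reflection in the hyperplane $\gen{p,\theta}=1$, so that $\gen{c_0,\dots,c_4}=\pf\rtimes\Cc_0$. Finally $c_5:=\iota c_4\iota$ is the inversion in the sphere with center $\theta/2$ and radius $1/\sqrt2$.

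This sphere is orthogonal to the mirrors of $c_1,\dots,c_4$ and meets that of $c_0$ at an angle $\pi/3$. The six mirrors thus bound a Coxeter simplex in hyperbolic $5$-space. So $\Cc:=\gen{c_0,\dots,c_5}$ is the Coxeter group whose diagram is a star with center $c_0$ and five arms. Sending $c_5$ to $c_4$ therefore defines a retraction
\[
\Phi:\Cc\to\pf\rtimes\Cc_0,\qquad\text{with }\ \Phi(\iota g\iota)=\Phi(g).
\]

Let $\Bc\subset\GL_2(\Hc)$ be generated by $u^\pm(\pf)$ and the diagonal matrices with entries in $Q_8$. The latter act by signed permutations with an even number of sign changes, so $\Bc$ acts through $\Cc$. We obtain a homomorphism $\Phi$ from $\Bc$ to the affine group of $\Hb$, with
\begin{equation}\label{eq:phi}
\Phi(u^+(b))p=p+b,\qquad\Phi(u^-(b))p=p+\bar b,\qquad\Phi(\diag(a,d))p=apd^{-1}.
\end{equation}
Suppose that $b,c\in\pf$ and that $a$ and $d':=d-ca^{-1}b$ lie in $Q_8$. Then the matrix $\mat abcd=u^-(ca^{-1})\diag(a,d')u^+(a^{-1}b)$ lies in $\Bc$, and
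\begin{equation}\label{eq:phi2}
\Phi\mat abcd\,p=(ap+b)\,d'^{-1}+\overline{ca^{-1}}.
\end{equation}

\subsection{Normal closures of small level}
In rank one, unipotent elements of large level generate a subgroup of infinite index. The following levels are small enough. Case (c) is closely related to the finiteness of certain locally toroidal polytopes of type $\{3,3,4,3,3\}$; see \cite{Pa}.

\begin{lemma}\label{lem:closure}
The normal closure of $u^+(I)$ in $\Lambda$ has finite index in the following cases:
\begin{enumerate}
\item[(a)] $I$ is $4\Z$, $(2+2i)\Z[i]$, $2\Z[\omega]$ or $3\Z[\omega]$, in the corresponding ring $\Oc$;
\item[(b)] $\Oc=\Z[\omega]+\Z[\omega]j$ and $I=(1-\gamma)\Oc$ with $\gamma\in\{-1,\omega\}$;
\item[(c)] $\Oc=\Hc$ and $I=2\Hc$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof in case (a)]
Here $\Oc/I$ is local, $\Oc^\times\to(\Oc/I)^\times$ is onto, and $\Oc^\times$ generates $\Oc$ additively. Let $w=\mat01{-1}0\in\Lambda$. In the quotient group, the images $U$ of $u^-(\Oc)$ and $T$ of the upper triangular subgroup are finite. It suffices to show that $UT\cup wUT$ is stable under left multiplication by $w$ and by $u^-(a)$, $a\in\Oc^\times$.

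The only product to consider is $u^-(a)wu^-(b)=wu^+(-a)u^-(b)$. If $b$ is a unit modulo $I$, we may take $b\in\Oc^\times$. Then $u^-(b)\in u^+(\Oc)wT$, and the product lies in $UT$. Otherwise we may change $b$ modulo $I$ so that $1-ab\in\Oc^\times$. Then $u^+(-a)u^-(b)\in UT$.
\end{proof}

\begin{proof}[Proof in case (b)]
Write $\Hb=\C\oplus\C j$. Let $r_1,r_2,r_3$ act on the first coordinate by $p\mapsto\bar p$, $e^{\pi i/3}\bar p$, $1-\bar p$. Let $r_7,r_6,r_5$ act in the same way on the second coordinate, and let $r_4=\iota$. These reflections satisfy the relations of the linear Coxeter diagram with labels $6,3,3,3,3,6$. The group they generate is the product of the image of $\Lambda$ and the finite group $\gen{r_1,r_2,r_4,r_6,r_7}$. The latter normalizes both that image and the image $N$ of our normal closure.

Let $g\in\gen{r_1r_2}$ be multiplication of the first coordinate by $\gamma$. Every $r_l$ with $l\ne3$ normalizes $\gen g$, and $r_3gr_3g$ is translation by $1-\bar\gamma\in I$. So $\gen g$ is normal modulo $N$. The same holds for the second coordinate. Dividing by these two finite normal subgroups replaces both labels $6$ by $3$, or both by $2$. The resulting Coxeter groups, of types $A_7$ and $A_1\times A_5\times A_1$, are finite.
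\end{proof}

\begin{proof}[Proof in case (c)]
After conjugation by $\diag(1+i,1)$, we are dealing with the normal closure $N$ of $u^+(2\pf)$ in $\Lambda'=\gen{u^+(\pf),u^-(\Hc)}$. We regard both as groups of transformations. They are normalized by $\Cc_0$.

We have $\Hc\rtimes\Cc_0=(\pf\rtimes\Cc_0)\rtimes V$, where $V$ is a four-group of symmetries of the fundamental alcove. It permutes $c_1,\dots,c_4$ transitively and fixes the vertex $\theta/2$, so it commutes with $c_5$. Hence $V':=\iota V\iota$ centralizes $c_0,c_4$ and permutes $c_1,c_2,c_3,c_5$ transitively, and $\Lambda'\Cc_0=\Cc V'$. It suffices to show that $\Cc/(\Cc\cap N)$ is finite.

Let $\kappa,\mu,\nu$ denote distinct elements of $\{1,2,3,5\}$. Let $\epsilon_{\mu\nu}$ be the central involution of the group $\gen{c_0,c_4,c_\mu,c_\nu}$ of type $D_4$. If $5$ is not among the three indices, then $\epsilon_{\mu\nu}$ is the reflection in a point of $\Hc$. Its commutator with $c_\kappa$ is then a translation in $2\pf$, so it lies in $N$. Using $V'$, we see that $\epsilon_{\mu\nu}$ commutes with $c_\kappa$ modulo $N$ in all cases. The $\epsilon_{\mu\nu}$ therefore generate a finite central subgroup of $\Cc/(\Cc\cap N)$, and we divide by it.

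Now $\epsilon_{\mu\nu}c_4c_\mu c_\nu$ is the reflection in the highest root of that $D_4$, and its product with $c_0$ has order $3$. So $(c_0c_4c_\mu c_\nu)^3=1$ in the quotient. Put $g=c_0c_4$ and $e_\mu=c_4c_\mu$, and let a prime denote conjugation by $g$. We have $g^3=1$, and $(ge)^3=1$ for $e=e_\mu$ and for $e=e_\mu e_\nu$. This says that $e''=e'e$. For $e=e_\mu$ it implies that $e_\mu$ commutes with $e_\mu'$. Comparing the relations for $e_\mu$, $e_\nu$ and $e_\mu e_\nu$ shows that $e_\mu$ commutes with $e'_\nu$. The $e_\mu$ and $e_\mu'$ thus generate a finite abelian group. It is normalized by $g$ and $c_4$, and the quotient by it is generated by $c_0$ and $c_4$, hence is finite.
\end{proof}

\section{A relation between four quaternionic factors}\label{sec:thin}

In this section we prove that $\Delta$ is not arithmetic when $G$ maps onto $\Df$.

Fix a basis $(x,y,t)$ of $F$. Call a basis \emph{admissible} if it has the same image in $H_1(F;\Fb_2)$ as this one. Let $\Omega$ be the set of homomorphisms $\sigma:F\to Q_8$ such that $\sigma(t)$ has order $4$ and $\sigma(x),\sigma(y)\notin\gen{\sigma(t)}$. This set is the same for all admissible bases. It has $96$ elements, which form four orbits under $\Aut(Q_8)$, represented by
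\begin{equation}\label{eq:four}
\sigma(x)=i,\qquad\sigma(t)=k,\qquad\sigma(y)\in\{i,-i,j,-j\}.
\end{equation}
All of them factor through the epimorphism $F\to\Df$ that sends $x,xy,t$ to $x,s,t$.

For an admissible basis $\beta=(x,y,t)$, write $X,Y,T$ for the functions $\sigma\mapsto\sigma(x),\sigma(y),\sigma(t)$ on $\Omega$. They have square $-1$, and $T$ anticommutes with $X$ and $Y$. Let $B$ be the $\Q$-algebra generated by $Y$ and $T$, and put
\[
M(\beta):=B+XB=\{a(T)+b(T)X+c(T)Y+d(T)XY\},
\]
where $a,b,c,d$ run over the rational polynomials of degree at most one.

In this section we normalize cocycles by $\varphi(t)=0$ and use the column $(\varphi(x),\varphi(y))$ as coordinates on $W_\sigma$. Let $J_\sigma(\beta',\beta)$ be the matrix that changes these coordinates to those of another admissible basis $\beta'=(x',y',t')$. The new coordinates are
\begin{equation}\label{eq:change}
\varphi(x')-(X'-1)v,\quad\varphi(y')-(Y'-1)v,\qquad\text{where }v=(T'-1)^{-1}\varphi(t').
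\end{equation}

\begin{proposition}[{\bf The invariant subspace}]\label{prop:relation}
All the matrices $J_\sigma(\beta',\beta)$ lie in $\Bc$. The transformation $p\mapsto\Phi(J)p$ of functions on $\Omega$, defined pointwise, takes $M(\beta)$ onto $M(\beta')$.
\end{proposition}

The property asserted here is preserved under composition and inversion of changes of basis. All $M(\beta)$ have the same dimension, so it is enough to check an inclusion. The kernel of $\Aut(F)\to\GL_3(\Fb_2)$ is generated by the moves $a\mapsto a^{-1}$ and $a\mapsto ab^2$ together with the Magnus generators $a\mapsto bab^{-1}$ and $a\mapsto a[b,c]$ \cite{MKS}, where $\{a,b,c\}=\{x,y,t\}$. Conjugating $t$ by $y$ differs from conjugating $x$ by $y^{-1}$ by an inner automorphism. Also $[x,y]=(xy)^2\cdot y^{-1}x^{-2}y\cdot y^{-2}$. So it suffices to treat the following moves, and those obtained from (1)--(3) by exchanging $x$ and $y$:
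\begin{enumerate}
\item[(1)] $t\mapsto t^{-1}$, $x\mapsto x^{-1}$, and conjugation of the whole basis;
\item[(2)] admissible moves $x\mapsto gxg'$ with $g,g'\in\gen{y,t}$;
\item[(3)] $t\mapsto ty^2$;
\item[(4)] $t\mapsto t(xy)^2$.
\end{enumerate}
Exchanging $x$ and $y$ replaces $M(\beta)$ by its image under $p\mapsto\bar p$. By \eqref{eq:phi} it conjugates $\Phi(J)$ by the same map. So the exchanged moves need no separate treatment.

\begin{proof}[Proof for the moves (1)--(3)]
For the moves in (1), $J$ is respectively $1$, $\diag(X,1)$ and $\diag(\sigma(g),\sigma(g))$, where $g$ is the conjugating element. The assertion is clear from \eqref{eq:phi}.

For (2) we have $J=\mat{\sigma(g)}b01$ with $b=\partial_yg+\sigma(g)X\partial_yg'$. Each value of $b$ is a sum of an even number of elements of $Q_8$, so it lies in $\pf$. Then $\Phi(J)p=\sigma(g)p+b$ lies in $\sigma(g)(B+XB)=M(\beta')$.

For (3), formula \eqref{eq:change} gives $v=-\frac12(1+T)(1+Y)\varphi(y)$ and $J=\mat1b0{YT}$, with $b=\frac12(X-1)(1+T)(1+Y)$. This $b$ lies in $B+XB$. Its values lie in $\pf$, since $\frac12(X-1)(1+T)$ is a unit of $\Hc$. Then $\Phi(J)p=(p+b)(YT)^{-1}$ lies in $B+XB=M(\beta')$.
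\end{proof}

\begin{proof}[Proof for the move (4)]
Put $S=XY$, so that $S\in\{\pm1,\pm T\}$ at each point of $\Omega$. We have $T'=S^2T$ and $\varphi(t')=T(1+S)\ell$, where $\ell=\varphi(x)+X\varphi(y)$. We claim that
\begin{equation}\label{eq:cases}
\Phi(J)p=\begin{cases}p&\text{if }S=-1,\\ -XpY+Y-X&\text{if }S=\pm T,\\ -p-2X&\text{if }S=1.\end{cases}
\end{equation}

If $S=-1$, then $J=1$. If $S=-T$, then $v=-\ell$ and
\[
J=\begin{pmatrix}X&-1-X\\Y-1&1+(Y-1)X\end{pmatrix}.
\]
Here \eqref{eq:phi2} applies, with $d'=Y$ and $ca^{-1}=X+XY$, and gives the stated map. That map is an involution. If $S=T$, then $S=-T'$. Performing the move twice does not change the coordinates, since $\varphi((xy)^4)=0$. So in this case $J$ is the inverse of the matrix above, and we get the same map.

If $S=1$, then $Y=-X$ and $v=(1-T)\ell$. We find that $J=U\big((1-X)(1-T)\big)$, where
\[
U(\mu):=\begin{pmatrix}1+\mu&\mu X\\X\mu&1+X\mu X\end{pmatrix},\qquad U(\mu)U(\mu')=U(\mu+\mu').
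\]
Thus $J=U(X-1)^{-1}U(T-1)^{-1}U(XT-1)$. For $e\in\{X,T,XT\}$, formula \eqref{eq:phi2} applies to $U(e-1)$, with $a=e$, $d'=XeX$ and $ca^{-1}=X(1+e)$. It shows that $\Phi(U(e-1))$ fixes $-X$ and has linear part $p\mapsto ep(XeX)^{-1}$. In the basis $1,X,T,XT$ these three linear maps are diagonal, with signs $(-,-,+,+)$, $(+,-,+,-)$ and $(+,-,-,+)$. Their product is $-1$. This proves \eqref{eq:cases}.

Now let $p=a(T)+b(T)X+c(T)Y+d(T)XY$. Then all cases of \eqref{eq:cases} are given by the single formula
\[
\Phi(J)p=-d(T')+\big(c(T')-1\big)X+\big(b(T')+1\big)Y-a(T')XY .
\]
Indeed, for $S=\pm T$ we have $T'=-T$ and $Xa(T)=a(T')X$. For $S=-1$ we have $T'=T$ and $Y=X$. For $S=1$ we have $T'=T$ and $Y=-X$. So $\Phi(J)p\in M(\beta')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} when $G$ maps onto $\Df$]
Choose the basis so that $x,xy,t$ map to $x,s,t$ in $\Df/\gen{s^2,t^2}\cong\Fb_2^3$. The $96$ homomorphisms $\Df\to Q_8$ found above then pull back to distinct elements of $\Omega$. So every $\sigma\in\Omega$ factors through $G$, and \eqref{eq:four} defines four distinct factors of $\Q[G]$.

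For $\alpha\in\Gamma$ the basis $\alpha\beta$ is admissible, $M(\alpha\beta)=M(\beta)$, and $J_\sigma(\alpha\beta,\beta)$ is the matrix of $\alpha^*$ on $W_\sigma$. By Proposition \ref{prop:relation}, the function $p_\alpha:\sigma\mapsto\Phi(J_\sigma(\alpha\beta,\beta))0$ lies in $M(\beta)$. For fixed $X$ and $T$, an element of $M(\beta)$ is an affine function of $Y$. Labelling the four points \eqref{eq:four} by $\sigma(y)$, we get
\[
p_\alpha(i)+p_\alpha(-i)=p_\alpha(j)+p_\alpha(-j)\qquad\text{for all }\alpha\in\Gamma .
\]
If $\Delta$ were arithmetic, some $\alpha^*$ would act as $u^+(b)$ with $0\ne b\in\pf$ on one of these four factors and trivially on the other three. This contradicts the relation.
\end{proof}

\section{Independence of the rank one factors}\label{sec:independence}

It remains to prove that $\Delta$ is arithmetic when $G$ does not map onto $\Df$. We first compare the rank one factors two at a time, and then pass to all of them by an averaging argument.

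\begin{lemma}\label{lem:twoQ8}
If $G$ does not map onto $\Df$, then any two factors $\sigma,\tau$ of type $Q_8$ satisfy $\tau(R_\sigma)\subset\{\pm1\}$.
\end{lemma}
\begin{proof}
Otherwise the two induced maps $H_1(F;\Fb_2)\to Q_8/\{\pm1\}$ have distinct kernels $\{0,v\}$ and $\{0,v'\}$. Choose a basis $(x,y,t)$ with $t\equiv v+v'$ and $xy\equiv v$. Then $\sigma,\tau\in\Omega$, so $F/(R_\sigma\cap R_\tau)$ is a quotient of $\Df$. Since $\sigma(xy)=\pm1$ and $\tau(xy)=\pm\tau(t)$, the elements $xy$ and $t$ generate a subgroup $C_4\times C_4$ of this nonabelian quotient. So the quotient is $\Df$.
\end{proof}

\subsection{Pairs of factors}
We order the types as in the table: $C_2<C_3<C_4<C_6<Q_8<\SL_2(\Fb_3)<Q_{12}$. If $G_\tau\le G_\sigma$ in this order and a subgroup of $G_\tau$ maps onto $G_\sigma$, then that subgroup is $G_\tau$ and the map is an isomorphism.

\begin{proposition}\label{prop:pairs}
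Assume that $G$ does not map onto $\Df$. Let $\tau\neq\sigma$ be rank one factors with $G_\tau\le G_\sigma$, and let $K$ be the kernel of $\rho_\tau$ on $\Gamma_\sigma\cap\Gamma_\tau$. Then $\rho_\sigma(K)$ contains the normal closure in $\Lambda$ of $u^+(I)$, for one of the ideals $I$ of Lemma \ref{lem:closure}.
\end{proposition}

Since $\Gamma_\sigma$ permutes the standard bases, it is enough to show that $\rho_\sigma(K)$ contains $u^+(I)$ for every standard basis. If $\qf=\Oc$ we may use $u^-(I)$ instead, as it is conjugate to $u^+(I)$ in $\Lambda$.

\begin{proof}[Proof when $G_\sigma$ is cyclic or $Q_{12}$]
Let $E=\gen{x,y}$ and $R'=E\cap R_\sigma\cap R_\tau$. Then $\mathfrak a:=\partial_y(R')$ is a left ideal of finite index in $\Oc$. We claim that $\rho_\sigma(K)\supset u^-((\gamma-1)\mathfrak a)$ for some $\gamma\neq1$ in $G_\sigma$.

If some $h\in E\cap R_\tau$ has $\sigma(h)\ne1$, use the slides $z\mapsto[h,w]z$ with $w\in R'$. Otherwise, by the property of our ordering, $\tau(E)=G_\tau$ and $E\cap R_\tau=E\cap R_\sigma$. Then $\tau(z)\ne1$, because $R_\tau\ne R_\sigma$. Choose $h\in E$ with $\tau(h)=\tau(z)$ and use the slides $z\mapsto hwh^{-1}zw^{-1}$. In both cases \eqref{eq:slide} shows that these slides lie in $K$ and act on $W_\sigma$ as $u^-((\sigma(h)-1)\partial_yw)$. This proves the claim. Passing to a power, we may assume that $\gamma$ is $-1$ or $\omega$.

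If $G_\sigma$ is cyclic, so is $G_\tau$, and $\mathfrak a$ contains $\partial_y[x,y]=\xi-1$. For $C_2$, $C_3$, $C_4$ this gives the levels $4$, $3$, $2+2i$ for every standard basis, as required.

For $C_6$ and $Q_{12}$ we show that $\mathfrak a=\Oc$ for every standard basis. This suffices: then $\rho_\sigma(\Gamma_\sigma\cap\Gamma_\tau)$ contains $\Lambda$, so $\Lambda$ normalizes $\rho_\sigma(K)$, which contains $u^-((\gamma-1)\Oc)$.

In both cases $\xi-1$ is a unit, which settles $C_6$. For $Q_{12}$, put $\bar E=E/R'\subset G_\tau\times G_\sigma$. The square of a $2$-element of $\bar E$ lying over $\pm j$ is $(\pm1,-1)$, so it is central and acts on $\Oc$ as $-1$. Hence $H^1(\bar E;\Oc/\mathfrak a)$ is killed by $2$. The commutator subgroup of $\bar E$ is nilpotent. Its Sylow $3$-subgroup is thus normal in $\bar E$, and it has no nonzero invariants in the $2$-primary part of $\Oc/\mathfrak a$, since it maps onto $\gen\omega$. So $H^1(\bar E;\Oc/\mathfrak a)=0$. The cocycle $\partial_y:\bar E\to\Oc/\mathfrak a$ is therefore a coboundary. It vanishes at $x$, and $\xi-1$ is a unit, so it is zero. As $\partial_yy=1$, we get $\mathfrak a=\Oc$.
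\end{proof}

\begin{proof}[Proof when $G_\sigma$ is $Q_8$ or $\SL_2(\Fb_3)$]
We show that $\rho_\sigma(K)\supset u^+(2\Hc)$ for each standard basis.

We first arrange that $\tau(z)$ is a $2$-element. If it is not, there is a homomorphism $\chi:G_\tau\to C_3$, whose kernel is a $2$-group, with $\chi\tau(z)\ne1$. Let $t$ be $x$ for $Q_8$ and $xy$ for $\SL_2(\Fb_3)$, so that $\sigma(t)$ has order $4$. Replacing $x$ by $zx$ if necessary, we have $\chi\tau(t)\ne1$. Then replace $z$ by $t^{4k}z$, with $k$ chosen so that $\chi\tau$ kills it. The new basis is standard. The coordinates on $W_\sigma$ have changed by a matrix $u^+(b)$, so the group $u^+(2\Hc)$ is unchanged.

Suppose $\tau(z)=1$. Then $\sigma(R_\tau\cap\gen{x,y})$ is a nontrivial normal subgroup of $G_\sigma$, so there is $h\in\gen{x,y}$ with $\tau(h)=1$ and $\sigma(h)=-1$. The automorphism $z\mapsto hzh^{-1}$ lies in $K$ and acts on $W_\sigma$ as $\diag(1,-1)$. The automorphisms that gave $u^+(\Hc)$ in Lemma \ref{lem:lattice} lie in $\Gamma_\sigma\cap\Gamma_\tau$. Taking commutators gives $u^+(2\Hc)$.

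Suppose $\tau(z)=-1$. In those same automorphisms, slide along $z^2$ instead of $z$. This gives elements of $K$ whose images generate $u^+(2\Hc)$.

Finally suppose that $\tau(z)$ has order $4$. Let $P$ be the normal subgroup of $\gen{x,z}$ consisting of the $w\in R_\tau$ at which all cocycles for $\tau$ vanish. It contains $h^m$ whenever $h\in\gen{x,z}$ and $\tau(h)$ has order $m>1$. The elements $\partial_zw$ with $w\in P\cap R_\sigma$ form an ideal $\mathfrak b$ of $\Z[\xi]$. Sliding $y$ along such $w$ shows that $\rho_\sigma(K)\supset u^+(\mathfrak b+\eta\mathfrak b)$. From $z^4$ and $[g,z]$ we see that $\mathfrak b$ contains $4$, and $\sigma(g)-1$ for all $g\in P$.

If $G_\sigma=\SL_2(\Fb_3)$, one of $x,xz,xz^2$ has order $3$ or $4$ under $\tau$. So $\mathfrak b$ contains $\xi^3-1=-2$, or it contains $\xi^4-1$, which divides $3$. Either way $2\in\mathfrak b$, and we are done. If $G_\sigma=Q_8$, then $G_\tau=C_4$ by Lemma \ref{lem:twoQ8}. Some $xz^k$ then has order $2$ under $\tau$, so $\xi^2-1=-2$ lies in $\mathfrak b$. The same argument with $x$ and $y$ exchanged gives $u^+(2\zeta)$, and together these generate $u^+(2\Hc)$.
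\end{proof}

\subsection{Arithmeticity}

\begin{proof}[Proof of Theorem \ref{thm:main} when $G$ does not map onto $\Df$]
Let $\sigma_1,\dots,\sigma_r$ be the rank one factors, listed by nondecreasing type, and write $\rho_i=\rho_{\sigma_i}$ and $\Delta_i=\rho_i(\Gamma)$. By Theorem \ref{thm:components}, it suffices to show that the image $\Delta'$ of $\Gamma$ in $\prod\Delta_i$ has finite index. We may assume $r\ge2$. Put $D_i=\Delta'\cap\Delta_i$.

By Proposition \ref{prop:pairs} and Lemma \ref{lem:closure}, $\Delta'$ has finite index image in each $\Delta_i\times\Delta_j$. It follows that $\Delta_i/D_i$ is virtually nilpotent, by the following argument of Bridson--Howie--Miller--Short \cite{BHMS}. The intersection over $j\neq i$ of the groups $\rho_i(\Gamma\cap\ker\rho_j)$ has finite index in $\Delta_i$, and its iterated commutators of length $r-1$ lie in $D_i$.

Choose $\Gamma_0\subset\Gamma$, normal and of finite index in $\Aut(F)$, whose image $Q_i$ in each $\Delta_i/D_i$ is nilpotent. Suppose that $\Delta'$ has infinite index. Then the image of $\Gamma_0$ has infinite index in the finitely generated nilpotent group $\prod Q_i$, and hence in its abelianization. So there are homomorphisms $f_i:\Gamma_0\to\Q$, not all zero, such that $f_i$ factors through $Q_i$ and
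\begin{equation}\label{eq:sum}
f_1+\dots+f_r=0 .
\end{equation}
Let $i$ be minimal with $f_i\neq0$. The group $\ker\rho_i\subset\Gamma_{\sigma_i}$ acts on $H_1(\Gamma_0;\Q)$ through a finite quotient and fixes $f_i$. By averaging we find a class $c\in H_1(\Gamma_0;\Q)$ that is fixed by $\ker\rho_i$ and has $f_i(c)\ne0$. We show that $f_j(c)=0$ for all $j>i$, which contradicts \eqref{eq:sum}.

Let $K=\ker\rho_i\cap\Gamma_{\sigma_j}$, and let $\bar f$ be the average of $f_j$ under $K$. Then $f_j(c)=\bar f(c)$. We may regard $\bar f$ as a homomorphism on $\rho_j(\Gamma_0)$ that is invariant under $\rho_j(K)$. It therefore extends to the group $\rho_j(K\Gamma_0)$, in which $\rho_j(\Gamma_0)$ is normal of finite index.

Every $\rho_j(\Gamma_{\sigma_j})$-conjugate of a matrix $u^+(b)$ has the form $1+X$, with $X\in U_z$ for some primitive $z$. By Proposition \ref{prop:horo} it has a power in $D_j$. So $f_j$ and its $K$-conjugates vanish on suitable powers of all these elements, and the same is true of $\bar f$. By Proposition \ref{prop:pairs} and Lemma \ref{lem:closure}, those of them that lie in $\rho_j(K)$ generate a finite index subgroup of $\rho_j(K\Gamma_0)$. Hence $\bar f=0$, and so $f_j(c)=0$.
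\end{proof}

\end{document}
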